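\documentclass[11pt,a4paper,reqno]{amsart}
\usepackage{times}
\usepackage{amsthm,amssymb,amsmath}
\allowdisplaybreaks

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\n}{\nabla}
\newcommand{\eps}{\varepsilon}
\newcommand{\Hh}{H_\hbar}
\newcommand{\Cc}{C_c^\infty}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\<}{\langle}
\renewcommand{\>}{\rangle}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exm}[thm]{Example}

\begin{document}

\title[Sharp Lieb--Thirring inequalities under an upper curvature bound]{Sharp Lieb--Thirring inequalities\\ under an upper curvature bound}
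\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\Hh=\hbar^2\n^*\n+V$ act on sections of a vector bundle over a three-dimensional Cartan--Hadamard manifold.
We prove that its Riesz means of order $\gamma\ge2$ are bounded by the corresponding phase space integrals for every $\hbar>0$.
In other words, the Lieb--Thirring inequality holds with the classical constant.
The connection and the matrix potential are arbitrary and no lower curvature bound is assumed.
We obtain the same bound on surfaces for $\gamma\ge5/2$, and for Dirichlet Laplacians up to dimension five for $\gamma\ge2$.
After an explicit shift of the energy these results hold on every complete manifold of the stated dimension with curvature bounded above and positive injectivity radius.
\end{abstract}

\maketitle

\section{Introduction}

This paper compares quantum and classical energy sums on curved spaces, for all values of Planck's constant and with the optimal constant.
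Let $M$ be a complete Riemannian manifold of dimension $n$ and let $E\to M$ be a Hermitian vector bundle with a metric connection $\n$.
For a Laplace type operator $L=\n^*\n+W$ and a Hermitian endomorphism field $V$ put $\Hh=\hbar^2L+V$.
With $a_-:=\max\{-a,0\}$, the quantum and the classical \emph{Riesz means} of order $\gamma$ are
\[
Z_Q^\gamma(\hbar)=\Tr\,(\Hh)_-^\gamma,\qquad
Z_C^\gamma(\hbar)=(2\pi\hbar)^{-n}\int_{T^*M}\tr\big(|p|^2\cdot\id+V(x)\big)_-^\gamma\,dp\,dx .
\]
Replacing $a_-^\gamma$ by $e^{-ta}$ gives the partition functions $Z_Q(\hbar)$ and $Z_C(\hbar)$.

B\"ar and Pf\"affle \cite{BP} showed that $Z_Q/Z_C\to1$ as $\hbar\searrow0$ on compact manifolds.
For positive $\hbar$ they bounded this quotient by curvature terms times a large constant, and they asked whether the constant can be taken to be $1$.
Their model is the Euclidean inequality $Z_Q\le Z_C$ of Golden, Symanzik, and Thompson \cite{G,S,T}.
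Since partition functions are Laplace transforms of Riesz means, that inequality is the weakest member, $\gamma=\infty$, of the family
\begin{equation}\label{eq:goal}
Z_Q^\gamma(\hbar)\,\le\,Z_C^\gamma(\hbar).
\end{equation}
This is the Lieb--Thirring inequality \cite{LT} with the classical constant.
On $\R^n$ it holds for $\gamma\ge3/2$ by the theorem of Laptev and Weidl \cite{LW}.
We ask whether it survives, for finite $\gamma$, in variable curvature.

Our main result, Theorem~\ref{thm:main}, says that \emph{\eqref{eq:goal} holds for all $\gamma\ge2$ on every three-dimensional Cartan--Hadamard manifold}, for any connection, any $W\ge0$, and any potential $V$.
More generally, it holds on a complete three-manifold with sectional curvature at most $\pi^2/R^2$ and injectivity radius at least $R$ as soon as $W\ge3\pi^2/R^2$.
Every closed three-manifold is covered for some $R$.
Neither a lower curvature bound nor the curvature of $\n$ enters, and the constant $1$ in \eqref{eq:goal} is optimal on each manifold.
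Corollary~\ref{cor:surface} gives the same statement on surfaces for $\gamma\ge5/2$.
For Dirichlet eigenvalues we reach dimension five.
If $\Omega$ is an open subset of a Cartan--Hadamard manifold of dimension $2\le n\le5$, then Theorem~\ref{thm:main} yields the Berezin type bound
\[
\sum_j\big(\lambda-\lambda_j(\Omega)\big)_+^2\,\le\,\frac{\mathrm{vol}(\Omega)}{(2\pi)^n}\int_{\R^n}(\lambda-|p|^2)_+^2\,dp .
\]
The question of \cite{BP} itself is answered in Section~\ref{sec:partition}.
We do not obtain \eqref{eq:goal} for general potentials in dimension $n\ge4$, and we do not reach the Euclidean exponent $3/2$.

The closest earlier result is due to Ilyin, Laptev, and Weinmann \cite{ILW}.
They prove \eqref{eq:goal} on hyperbolic space for $\gamma\ge3/2$, even after subtracting the bottom of the spectrum, by running the Laptev--Weidl induction along flat horospheres.
The Dirichlet bounds of Berezin and Li--Yau \cite{Ber,LY} were extended to homogeneous spaces by Strichartz \cite{Str}; see \cite{DZ} for recent work on hyperbolic space.
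All these arguments use the symmetries of the space.
Commutator identities \cite{Stu,HS,EHI} give sharp bounds for $\gamma\ge2$ on submanifolds of Euclidean space, but with an extrinsic mean curvature term added to the operator.
On a general Cartan--Hadamard manifold the heat kernel comparison of Debiard, Gaveau, and Mazet \cite{DGM} gives $Z_Q\le Z_C$, and through Lieb's method \cite{L} it gives \eqref{eq:goal} up to a factor larger than $1$.
To our knowledge the classical constant was not known there for any finite $\gamma$ in any dimension $n\ge2$.
There is a real obstacle: the pointwise comparison which works for the heat kernel is false for every finite $\gamma$ (Proposition~\ref{prop:pointwise}).
For the Euclidean theory we refer to \cite{FLW}, and to \cite{RS} for recent progress below $\gamma=3/2$.

Our method is to restrict a density matrix to all geodesics.
The kinetic and the potential energy are exact averages over geodesics, and the curvature bound controls the Hilbert--Schmidt norm.
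What remains is an inequality on the real line with a non-local weight.
In dimension three we deduce it from an uncertainty principle for density matrices (Lemma~\ref{lem:uncertainty}) and the one-dimensional Lieb--Thirring inequality, and no constant is lost.
Combining the invariance of the Liouville measure with a Jacobian comparison goes back to Croke's four-dimensional isoperimetric inequality \cite{Cr}, see also \cite{KK,CGW}.
The dual formulation by density matrices is standard \cite{FLW}.

\section{The Riesz means}\label{sec:setting}

Throughout, $M$ is a complete connected Riemannian manifold without boundary, $n=\dim M\ge2$, and $E\to M$ is a Hermitian bundle of rank $m$ with a metric connection $\n$.
Real bundles may be complexified.
We write $\<\cdot,\cdot\>$ for the metric of $E$ and $(\cdot,\cdot)$ for $L^2$-products.
The norm $|\cdot|$ of a matrix is its Hilbert--Schmidt norm, and $\Delta=d^*d\ge0$.

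Let $V$ and $W$ be locally bounded Borel fields of Hermitian endomorphisms of $E$ and let $\Omega\subset M$ be open, possibly $\Omega=M$.
The operator
\begin{equation}\label{eq:H}
\Hh:=\hbar^2(\n^*\n+W)+V
\end{equation}
has the quadratic form $Q(u)=(\Hh u,u)$ on $\Cc(\Omega,E)$.
Let $\lambda_1\le\lambda_2\le\dots$ be the min-max values of $Q$ and put
\begin{align*}
Z_Q^\gamma(\hbar)&:=\sum_j(\lambda_j)_-^\gamma,\\
Z_C^\gamma(\hbar)&:=(2\pi\hbar)^{-n}\int_{T^*\Omega}\tr\big(|p|^2\cdot\id+V(x)\big)_-^\gamma\,dp\,dx
=\hbar^{-n}C_{\gamma,n}\int_\Omega\tr V_-^{\gamma+n/2}\,dx,
\end{align*}
where $C_{\gamma,n}:=(2\pi)^{-n}\int_{\R^n}(1-|p|^2)_+^\gamma\,dp$.
If $Z_Q^\gamma$ is finite, then $\Hh$ is bounded below, and its Friedrichs extension has discrete negative spectrum consisting of the negative $\lambda_j$.
We will need
\begin{equation}\label{eq:constants}
C_{3,1}=\frac{16}{35\pi},\qquad C_{2,3}=\frac4{105\pi^2},\qquad C_{\gamma,3}=C_{\gamma,1}\,C_{\gamma+1/2,2}.
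\end{equation}

For $R\in(0,\infty]$ we say that $M$ satisfies $(\mathrm C_R)$ if its sectional curvature is at most $\pi^2/R^2$ and its injectivity radius is at least $R$.

\begin{exm}
Condition $(\mathrm C_\infty)$ holds precisely for the Cartan--Hadamard manifolds, i.e.\ the complete simply connected manifolds of nonpositive sectional curvature.
They satisfy $(\mathrm C_R)$ for every $R$.
\end{exm}

\begin{exm}
A closed manifold with injectivity radius $\iota$ and sectional curvature at most $K$ satisfies $(\mathrm C_R)$ with $R=\min\{\iota,\pi/\sqrt K\}$.
Here $R=\iota$ if $K\le0$.
\end{exm}

We use two facts from Riemannian geometry, see \cite[Ch.~III and VII]{Ch}.
Equip the unit tangent bundle $SM$ with the measure $dv=d\theta\,dx$, where $d\theta$ is the rotation invariant \emph{probability} measure on $S_xM$.
Let $c_v$ be the geodesic with $\dot c_v(0)=v$.
By Liouville's theorem
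\begin{equation}\label{eq:liouville}
\int_{SM}f(\dot c_v(s))\,dv=\int_{SM}f(v)\,dv\qquad\text{for all }s\in\R .
\end{equation}
Under $(\mathrm C_R)$ with $R<\infty$, G\"unther's theorem bounds the volume density in polar coordinates from below by that of the sphere of curvature $\pi^2/R^2$.
If $\sigma_n$ denotes the area of the unit sphere in $\R^n$, this gives
\begin{equation}\label{eq:guenther}
\sigma_n\int_{S_xM}\int_0^Rf(c_\theta(r))\Big(\frac R\pi\sin\frac{\pi r}R\Big)^{n-1}dr\,d\theta\,\le\,\int_Mf(y)\,dy
\end{equation}
for every $x\in M$ and every measurable $f\ge0$.

From spectral theory we use the one-dimensional theorem of Laptev and Weidl \cite{LW}, see also \cite{BL}.
For a bounded, compactly supported function $U$ on $\R$ with values in the Hermitian $m\times m$-matrices it states that
\begin{equation}\label{eq:LW}
\Tr\Big(-\frac{d^2}{ds^2}+U\Big)_-^3\,\le\,C_{3,1}\int_\R\tr U_-^{7/2}\,ds .
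\end{equation}

\section{The estimates on the line}\label{sec:line}

In this section $A\subset\R$ is a bounded Borel set and $w=(w_1,\dots,w_N)$ is a finite family in $H^1(\R,\C^m)$ whose members vanish outside $A$.
No orthogonality is assumed.
The kernel
\[
G(s,t):=\sum_jw_j(s)\,w_j(t)^*
\]
defines a nonnegative operator $G$ of finite rank.
For a bounded Borel function $U$ on $A$ with values in the Hermitian matrices we put
\[
\cE_n(w,U):=\sum_j\int\big(n|w_j'|^2+\<Uw_j,w_j\>\big)\,ds+\frac{\sigma_n}4\iint|s-t|^{n-1}|G(s,t)|^2\,ds\,dt .
\]
Our goal is the inequality
\begin{equation}\label{eq:line}
\cE_n(w,U)\,\ge\,-\tfrac12\,C_{2,n}\int_A\tr U_-^{2+n/2}\,ds .
\end{equation}

We start with an uncertainty principle.
Its proof is a Cauchy--Schwarz argument in an eigenbasis, of the kind used for the quantum Cram\'er--Rao bound \cite{BC}; see \cite{Laf} for related inequalities.

\begin{lem}\label{lem:uncertainty}
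Put $T:=\sum_j\|w_j'\|^2$ and $X:=\iint|s-t|^2|G(s,t)|^2\,ds\,dt$.
Then
\[
\Tr G^{3/2}\,\le\,\tfrac32\sqrt{T\,X}.
\]
\end{lem}

\begin{proof}
We work in $L^2(I,\C^m)$, where $I$ is a bounded open interval containing $\overline A$.
Let $x$ be the operator of multiplication by $s$.
Choose an orthonormal basis $e_1,e_2,\dots$ with $Ge_a=g_ae_a$, where $g_a>0$ for $a\le r$ and $g_a=0$ for $a>r$.
For $a\le r$ the function $e_a$ is a linear combination of the $w_j$, so it lies in $H_0^1(I,\C^m)$.
For $a\le r$ and all $b$ put
\[
x_{ab}:=(xe_a,e_b),\qquad d_{ab}:=(e_a',e_b),\qquad c_{ab}:=-\re\big(d_{ab}\,\overline{x_{ab}}\big).
\]
If also $b\le r$, then $x_{ba}=\overline{x_{ab}}$ and $d_{ba}=-\overline{d_{ab}}$, hence $c_{ba}=-c_{ab}$.
Integration by parts gives $1=-2\re(e_a',xe_a)=2\sum_bc_{ab}$.
Let $\sum'$ denote the sum over all pairs with $a\le r$ and $b>a$.
Then
\begin{equation}\label{eq:pairs}
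\Tr G^{3/2}=2\,{\sum}'\big(g_a^{3/2}-g_b^{3/2}\big)\,c_{ab}.
\end{equation}
Since $X$ is the squared Hilbert--Schmidt norm of the commutator $[x,G]$, we have
\[
X=2\,{\sum}'(g_a-g_b)^2|x_{ab}|^2,\qquad
T=\sum_{a\le r}g_a\|e_a'\|^2\,\ge\,{\sum}'(g_a+g_b)|d_{ab}|^2 .
\]
The concavity of the square root yields
\[
\big|g_a^{3/2}-g_b^{3/2}\big|=\frac32\Big|\int_{g_b}^{g_a}\sqrt y\,dy\Big|\le\frac32\,|g_a-g_b|\sqrt{\frac{g_a+g_b}2}.
\]
Inserting this into \eqref{eq:pairs} and applying the Cauchy--Schwarz inequality, we obtain $\Tr G^{3/2}\le\frac3{\sqrt2}\sqrt T\sqrt{X/2}$.
\end{proof}

\begin{prop}\label{prop:three}
If $n=3$, then \eqref{eq:line} holds for every $U$.
\end{prop}

\begin{proof}
Extend $U$ by zero.
We keep the notation of the previous proof and put
\[
\mu_a:=-\int\big(|e_a'|^2+\<Ue_a,e_a\>\big)\,ds\qquad(a\le r).
\]
We split the kinetic term as $3T=T+2T$.
Since $\sigma_3/4=\pi$,
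\[
\cE_3(w,U)=-\sum_{a\le r}\mu_ag_a+2T+\pi X .
\]
By Lemma~\ref{lem:uncertainty},
\[
2T+\pi X\,\ge\,2\sqrt{2\pi TX}\,\ge\,\beta\sum_{a\le r}g_a^{3/2},\qquad\beta:=\tfrac43\sqrt{2\pi}.
\]
For $g\ge0$ and $\mu\in\R$ one has $\mu g-\beta g^{3/2}\le\frac4{27\beta^2}\mu_+^3=\frac1{24\pi}\mu_+^3$.
The $e_a$ are orthonormal and $y\mapsto y_-^3$ is convex.
Hence Jensen's inequality for the spectral measures shows that $\sum_a(\mu_a)_+^3$ is at most the left hand side of \eqref{eq:LW}.
Therefore
\[
\cE_3(w,U)\,\ge\,-\frac1{24\pi}\sum_{a\le r}(\mu_a)_+^3\,\ge\,-\frac{C_{3,1}}{24\pi}\int_A\tr U_-^{7/2}\,ds .
\]
By \eqref{eq:constants} we have $\frac{C_{3,1}}{24\pi}=\frac2{105\pi^2}=\frac12C_{2,3}$.
\end{proof}

For constant potentials a Fourier argument covers more dimensions.

\begin{prop}\label{prop:five}
If $2\le n\le5$ and $U=-\lambda\cdot\id$ with $\lambda\in\R$, then \eqref{eq:line} holds.
\end{prop}

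\begin{proof}
We may assume $\lambda>0$.
Define the real, continuous, even function $B$ by
\[
B(|z|)=(2\pi)^{-n}\int_{\R^n}(\lambda-|\xi|^2)_+\,e^{i\xi\cdot z}\,d\xi,\qquad z\in\R^n .
\]
We claim that every compactly supported $u\in H^1(\R,\C^m)$ satisfies
\begin{equation}\label{eq:claim}
n\|u'\|^2-\lambda\|u\|^2\,\ge\,-\frac{\sigma_n}2\iint|s-t|^{n-1}B(s-t)\re\<u(s),u(t)\>\,ds\,dt .
\end{equation}
By approximation we may take $u$ smooth.
The function $h(r):=\re\int\<u(s+r),u(s)\>\,ds$ is smooth, even, and compactly supported.
It has the form $h(r)=\int f(k)e^{ikr}dk$ with $f\ge0$, and $h(0)=\|u\|^2$, $h''(0)=-\|u'\|^2$.
Now regard $h(|z|)$ as a test function on $\R^n$ and write
\[
h(|z|)=\int_{\R^n}F(|\xi|^2)\,e^{i\xi\cdot z}\,d\xi
\]
with $F$ real and rapidly decreasing.
The function $F$ may change sign.
Restricting to a coordinate axis gives $f(k)=\int_{\R^{n-1}}F(k^2+|\eta|^2)\,d\eta$.
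In polar coordinates this shows
\begin{equation}\label{eq:abel}
\int_y^\infty F(\mu)\,(\mu-y)^{(n-3)/2}\,d\mu\,\ge\,0\qquad\text{for all }y\ge0 .
\end{equation}
It follows that
\begin{equation}\label{eq:hinge}
\int_0^\infty F(\mu)\,(\mu-\kappa)_+\,d\mu\,\ge\,0\qquad\text{for all }\kappa\ge0 .
\end{equation}
Indeed, for $n=5$ this is \eqref{eq:abel}.
For $n<5$ multiply \eqref{eq:abel} by $(y-\kappa)^{(3-n)/2}$, integrate over $y>\kappa$, and use that $\int_\kappa^\mu(\mu-y)^{(n-3)/2}(y-\kappa)^{(3-n)/2}dy$ is a positive constant times $\mu-\kappa$.

The function $\Phi(\mu):=\mu^{(n-2)/2}(\mu-\lambda)_+$ is convex on $[0,\infty)$ and vanishes near $0$.
So it is the integral of the functions $(\mu-\kappa)_+$ against the nonnegative measure $\Phi''(d\kappa)$, which has polynomial growth.
By \eqref{eq:hinge},
\[
\int_{\R^n}F(|\xi|^2)\,(|\xi|^2-\lambda)_+\,d\xi=\frac{\sigma_n}2\int_0^\infty F(\mu)\,\Phi(\mu)\,d\mu\,\ge\,0 .
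\]
Writing $(|\xi|^2-\lambda)_+=|\xi|^2-\lambda+(\lambda-|\xi|^2)_+$ turns this into
\[
-n\,h''(0)-\lambda\,h(0)+\int_{\R^n}B(|z|)\,h(|z|)\,dz\,\ge\,0,
\]
which is \eqref{eq:claim}.

Sum \eqref{eq:claim} over $u=w_j$.
The kernel $G(s,t)$ vanishes unless $s\in A$, and
\[
|B(s-t)|\,|\tr G(s,t)|\le\tfrac12|G(s,t)|^2+\tfrac m2B(s-t)^2 .
\]
Hence, by Plancherel's theorem,
\[
\cE_n(w,U)\ge-\frac{m|A|\sigma_n}4\int_\R|r|^{n-1}B(r)^2\,dr=-\frac{m|A|}2\,C_{2,n}\,\lambda^{2+n/2}.\qedhere
\]
\end{proof}

Geodesics are under control only up to length $R$, so we have to cut off the kernel.
For $R<\infty$ let $\zeta(s):=\sqrt{2/R}\,\cos(\pi s/R)$ if $|s|\le R/2$ and $\zeta(s):=0$ otherwise.
Its autocorrelation
\[
\chi(r):=\int\zeta(s)\,\zeta(s+r)\,ds
\]
is even and nonnegative and vanishes for $|r|\ge R$.

\begin{lem}\label{lem:cutoff}
Let $2\le n\le5$.
\begin{itemize}
\item[(a)] For $0\le r\le R$ we have $\chi(r)^2\,r^{n-1}\le\big(\frac R\pi\sin\frac{\pi r}R\big)^{n-1}$.
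\item[(b)] Under the assumptions of Proposition~\ref{prop:three} or of Proposition~\ref{prop:five},
\begin{multline*}
\sum_j\int\Big(n|w_j'|^2+\frac{n\pi^2}{R^2}|w_j|^2+\<Uw_j,w_j\>\Big)ds\\
+\frac{\sigma_n}4\iint\chi(s-t)^2|s-t|^{n-1}|G(s,t)|^2\,ds\,dt\,\ge\,-\tfrac12\,C_{2,n}\int_A\tr U_-^{2+n/2}\,ds .
\end{multline*}
\end{itemize}
\end{lem}

\begin{proof}
(a) By scaling let $R=\pi$.
It suffices to show $\chi(r)\le(\sin r/r)^2$.
Put $y=r/2$.
We have $\cos(s-y)\cos(s+y)=\cos^2y-\sin^2s$.
The substitution $\sin s=\cos y\,\sin\alpha$ satisfies $ds\le\cos y\,d\alpha$, so
\[
\chi(r)=\frac2\pi\int_{|s|\le\frac\pi2-y}(\cos^2y-\sin^2s)\,ds\le\frac2\pi\cos^3y\int_{-\pi/2}^{\pi/2}\cos^2\alpha\,d\alpha=\cos^3y .
\]
On $[0,\pi/2]$ we have $\cos y\le1-y^2/3\le(1-y^2/6)^2\le(\sin y/y)^2$.
Hence $\chi(r)\le(\cos y\,\sin y/y)^2=(\sin r/r)^2$.

(b) This is the usual IMS localization.
For an integer $\nu\ge2$ put $\eps=R/\nu$ and $\zeta_k(s)=\sqrt\eps\,\zeta(s-k\eps)$, $k\in\mathbb Z$.
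Almost everywhere exactly $\nu$ of these functions are nonzero, and
\[
\sum_k\zeta_k^2=1,\qquad\sum_k\zeta_k\zeta_k'=0,\qquad\sum_k(\zeta_k')^2=\frac{\pi^2}{R^2}.
\]
Apply \eqref{eq:line} to the finitely many nonzero functions $\zeta_kw_j$.
The terms which are quadratic in these functions add up to the first line of the assertion.
The kernel of the new family is $\sum_k\zeta_k(s)\zeta_k(t)\,G(s,t)$.
As $\nu\to\infty$ the Riemann sums $\sum_k\zeta_k(s)\zeta_k(t)$ converge boundedly to $\chi(s-t)$.
\end{proof}

\section{The classical and quantum Riesz means}\label{sec:main}

\begin{thm}\label{thm:main}
Let $M$ be a complete $n$-dimensional Riemannian manifold satisfying $(\mathrm C_R)$ for some $R\in(0,\infty]$ and let $\Omega\subset M$ be open.
Let $\Hh$ be as in \eqref{eq:H} with $W\ge n\pi^2/R^2$.
Assume that
\begin{itemize}
\item[(i)] $n=3$, or
\item[(ii)] $2\le n\le5$ and $V$ is a constant multiple of the identity.
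\end{itemize}
Then for all $\gamma\ge2$ and all $\hbar>0$
\[
Z_Q^\gamma(\hbar)\,\le\,Z_C^\gamma(\hbar).
\]
\end{thm}

\begin{proof}
Replacing $V$ by $\hbar^{-2}V$, we may assume $\hbar=1$.
We first treat $\gamma=2$ and may suppose that $Z_C^2:=Z_C^2(1)$ is finite.
Put
\[
Q_R(u):=\int_\Omega\Big(|\n u|^2+\frac{n\pi^2}{R^2}|u|^2+\<Vu,u\>\Big)dx\,\le\,Q(u).
\]
We show that all $u_1,\dots,u_N\in\Cc(\Omega,E)$ satisfy
\begin{equation}\label{eq:key}
\sum_jQ_R(u_j)+\frac12\sum_{j,k}|(u_j,u_k)|^2\,\ge\,-\frac12\,Z_C^2 .
\end{equation}
It is enough to do this for $R<\infty$, since the case $R=\infty$ follows by letting $R\to\infty$.
Extend the $u_j$ by zero and let $\cG(x,y):=\sum_ju_j(x)\otimes u_j(y)^*$.
Then
\[
\|\cG\|^2:=\int_M\int_M|\cG(x,y)|^2\,dx\,dy=\sum_{j,k}|(u_j,u_k)|^2 .
\]

Fix $\ell>2$ and $\psi\in\Cc((0,\ell))$ with $0\le\psi\le1$, $|\psi'|\le2$, and $\psi=1$ on $[1,\ell-1]$.
Put $a:=\int\psi^2$ and $b:=\int(\psi')^2$, so that $\ell-2\le a\le\ell$ and $b\le8$.
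For $v\in SM$ we trivialize $E$ along $c_v$ by a parallel orthonormal frame and set
\begin{gather*}
w_j^v(s):=\psi(s)\,u_j(c_v(s)),\qquad U^v(s):=V(c_v(s)),\\
A^v:=\{s\in(0,\ell)\mid c_v(s)\in\Omega\}.
\end{gather*}
The geodesic need not be injective.
Lemma~\ref{lem:cutoff}(b) applies to these data, and its terms do not depend on the frame.
We integrate it over $v\in SM$, one term at a time.

By \eqref{eq:liouville} the right hand side integrates to $-\frac\ell2Z_C^2$.
In the same way
\[
\int_{SM}\int|w_j^v|^2\,ds\,dv=a\|u_j\|^2,\qquad\int_{SM}\int\<U^vw_j^v,w_j^v\>\,ds\,dv=a\,(Vu_j,u_j).
\]
The derivative of $w_j^v$ is $\psi'u_j+\psi\n_{\dot c_v}u_j$.
The mixed term $\re\<\n_vu_j,u_j\>$ is odd in $v$, and $\int_{S_xM}|\n_\theta u_j|^2d\theta=\frac1n|\n u_j(x)|^2$.
Thus
\[
\int_{SM}\int n|(w_j^v)'|^2\,ds\,dv=a\|\n u_j\|^2+nb\|u_j\|^2 .
\]

The curvature enters only in the remaining term.
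Parallel transport is unitary, so the kernel $G^v$ of the family $w^v$ satisfies
\[
|G^v(s,t)|=\psi(s)\psi(t)\,|\cG(c_v(s),c_v(t))| .
\]
By \eqref{eq:liouville} the function
\[
\Theta(r):=\int_{SM}|\cG(c_v(s),c_v(s+r))|^2\,dv
\]
is independent of $s$, and the substitution $v\mapsto-v$ shows that it is even.
Moreover $\int\psi(s)^2\psi(s+r)^2ds\le a$.
Lemma~\ref{lem:cutoff}(a) and \eqref{eq:guenther} now give
\begin{align*}
\frac{\sigma_n}4\int_{SM}\iint\chi(s-t)^2|s-t|^{n-1}|G^v(s,t)|^2\,ds\,dt\,dv
&\le\frac{a\sigma_n}2\int_0^R\chi(r)^2r^{n-1}\Theta(r)\,dr\\
&\le\frac a2\,\|\cG\|^2 .
\end{align*}
Altogether
\[
a\sum_jQ_R(u_j)+nb\sum_j\|u_j\|^2+\frac a2\|\cG\|^2\,\ge\,-\frac\ell2\,Z_C^2 .
\]
Dividing by $\ell$ and letting $\ell\to\infty$ proves \eqref{eq:key}.

Let $e_1,\dots,e_N\in\Cc(\Omega,E)$ be orthonormal and choose $u_j=\sqrt{Q(e_j)_-}\;e_j$ in \eqref{eq:key}.
Since $Q_R\le Q$, we find
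\[
\sum_jQ(e_j)_-^2\,\le\,Z_C^2 .
\]
Take subspaces of $\Cc(\Omega,E)$ which nearly realize the min-max values $\lambda_1,\dots,\lambda_N$ and diagonalize $Q$ on their sum.
The last inequality then gives $\sum_{j\le N}(\lambda_j)_-^2\le Z_C^2$ for every $N$.
This is the assertion for $\gamma=2$.

For $\gamma>2$ we follow Aizenman and Lieb \cite{AL}.
There is $c_\gamma>0$ with
\[
y_-^\gamma=c_\gamma\int_0^\infty z^{\gamma-3}(y+z)_-^2\,dz\qquad\text{for all }y\in\R .
\]
Apply the case $\gamma=2$ to $V+z\cdot\id$ and integrate against $c_\gamma z^{\gamma-3}dz$.
\end{proof}

\begin{cor}\label{cor:surface}
Let $M$ be a complete surface satisfying $(\mathrm C_R)$ and let $\Hh$ be as in \eqref{eq:H} with $W\ge3\pi^2/R^2$ and arbitrary $V$.
Then $Z_Q^\gamma(\hbar)\le Z_C^\gamma(\hbar)$ for all $\gamma\ge5/2$ and all $\hbar>0$.
\end{cor}

\begin{proof}
Let $\hbar=1$ and $\delta=\gamma-\frac12\ge2$.
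The product $M\times\R$ satisfies $(\mathrm C_R)$.
Pull back $E$, $\n$, $W$, and $V$, and apply Theorem~\ref{thm:main}(i) on $\Omega\times(0,\ell)$.
Separation of variables gives
\[
\sum_j\frac1\ell\sum_{k\ge1}\Big(\lambda_j+\frac{\pi^2k^2}{\ell^2}\Big)_-^\delta\,\le\,C_{\delta,3}\int_\Omega\tr V_-^{\gamma+1}\,dx .
\]
As $\ell\to\infty$ the $j$-th term tends to $C_{\delta,1}(\lambda_j)_-^\gamma$.
Fatou's lemma and \eqref{eq:constants} finish the proof.
\end{proof}

\begin{rem}
On no manifold can $Z_C^\gamma$ be replaced by $\vartheta Z_C^\gamma$ with $\vartheta<1$.
To see this, take $V=-\id$ on a small ball $\Omega$.
Then $Z_Q^\gamma/Z_C^\gamma\to1$ as $\hbar\searrow0$ by Weyl's law.
\end{rem}

On a Cartan--Hadamard manifold the heat kernel on the diagonal is at most the Euclidean one \cite{DGM}.
The analogous statement for Riesz means fails, so the averaging over base points in our proof cannot be dropped.

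\begin{prop}\label{prop:pointwise}
For every $\gamma>0$ there are a three-dimensional Cartan--Hadamard manifold and a point $o$ such that the kernel of $(\Delta-1)_-^\gamma$ at $(o,o)$ is larger than its Euclidean value $C_{\gamma,3}$.
\end{prop}

\begin{proof}
Let $0\le q\in\Cc((0,\infty))$ and $\eps>0$.
Let $f$ solve $f''=\eps qf$ with $f(0)=0$ and $f'(0)=1$.
The metric $dr^2+f(r)^2g_{S^2}$ on $\R^3$ is complete.
Its sectional curvatures lie between the nonpositive numbers $-f''/f$ and $(1-(f')^2)/f^2$.

Only radial functions contribute to the kernel at the origin $o$.
Multiplication by $\sqrt{4\pi}\,f$ transforms the radial part of $\Delta$ into $-d^2/dr^2+\eps q$ on the half-line with Dirichlet condition.
Let $y_k$ solve $-y_k''+\eps qy_k=k^2y_k$ with $y_k(0)=0$ and $y_k'(0)=1$.
The associated spectral measure is $\frac2\pi k^2D(k)^{-1}dk$, where $D(k)$ is the constant value of $k^2y_k^2+(y_k')^2$ to the right of the support of $q$.
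The derivative of the last expression is $2\eps qy_ky_k'$.
Hence, uniformly in $k\in(0,1]$,
\[
D(k)=1+\eps\int q(r)\,\frac{\sin2kr}k\,dr+O(\eps^2).
\]
The kernel in question is therefore
\[
\frac1{2\pi^2}\int_0^1(1-k^2)^\gamma\frac{k^2\,dk}{D(k)}=C_{\gamma,3}-\frac\eps{2\pi^2}\int q(r)\,p(r)\,dr+O(\eps^2),
\]
where $p(r)=\int_0^1(1-k^2)^\gamma k\sin(2kr)\,dk$.
This is a positive multiple of the Bessel expression $r^{-\gamma-1/2}J_{\gamma+3/2}(2r)$, which takes negative values.
Choose $q\ne0$ supported where $p<0$, and $\eps$ small.
\end{proof}

\section{The partition functions}\label{sec:partition}

Let now $\Omega=M$ be closed, let $V$ and $W$ be smooth with $W\ge w_0\in\R$, and fix $t>0$.
The partition functions are
\[
Z_Q(\hbar)=\Tr e^{-t\Hh},\qquad Z_C(\hbar)=(4\pi t\hbar^2)^{-n/2}\int_M\tr e^{-tV(x)}\,dx .
\]

\begin{cor}\label{cor:partition}
Let $M$ be a closed manifold of dimension $2$ or $3$ satisfying $(\mathrm C_R)$.
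Then for all $t,\hbar>0$
\[
\frac{Z_Q(\hbar)}{Z_C(\hbar)}\,\le\,\exp\Big(\Big(\frac{3\pi^2}{R^2}-w_0\Big)t\hbar^2\Big).
\]
\end{cor}

\begin{proof}
Adding a constant to $W$, we may assume $w_0=3\pi^2/R^2$.
Apply Theorem~\ref{thm:main} or Corollary~\ref{cor:surface} with $\gamma=3$ to $V-z\cdot\id$ and use $e^{-ty}=\frac{t^4}6\int_\R(y-z)_-^3e^{-tz}dz$.
\end{proof}

\begin{rem}
On the unit sphere $S^3$ we have $R=\pi$, and $\Delta+w_0$ has the eigenvalues $k^2-1+w_0$ with multiplicity $k^2$.
For $V=0$ Poisson summation gives $Z_Q/Z_C=e^{(1-w_0)t\hbar^2}(1+O(\hbar^\infty))$.
Thus the threshold $3\pi^2/R^2$ in Theorem~\ref{thm:main}(i) cannot be replaced by a number below $\pi^2/R^2$.
\end{rem}

For the partition function alone, the classical comparison argument of \cite{DGM,CY} suffices, and it works in all dimensions.
We include it in order to answer the question of \cite{BP} completely.

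\begin{prop}\label{prop:heat}
For every $n$ there is a constant $c(n)$ such that on each closed $n$-manifold satisfying $(\mathrm C_R)$ we have
\[
Z_Q(\hbar)\,\le\,e^{(c(n)R^{-2}-w_0)t\hbar^2}\,Z_C(\hbar)\qquad\text{for all }t,\hbar>0 .
\]
\end{prop}

\begin{proof}
Let $k_\tau$ be the heat kernel of $\Delta$.
From the Golden--Thompson and Hess--Schrader--Uhlenbrock inequalities it is shown in \cite[proof of Prop.~4.5]{BP} that
\[
Z_Q(\hbar)\le e^{-w_0t\hbar^2}\int_Mk_{t\hbar^2}(x,x)\,\tr e^{-tV(x)}\,dx .
\]
Rescale to $R=\pi$ and let $\bar k(\tau,r)$ be the heat kernel of the unit $n$-sphere as a function of the distance.
It is decreasing in $r$ \cite{CY}.
At the antipode it has a smooth minimum, so $\partial_r\bar k(\tau,\pi)=0$ and $\partial_\tau\bar k(\tau,\pi)\ge0$.

Fix $x$ and put $u(\tau,y)=\bar k(\tau,\min\{d(x,y),\pi\})$.
Laplacian comparison gives $(\partial_\tau+\Delta)u\ge0$ where $d(x,y)<\pi$.
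Elsewhere $u$ is constant in $y$ and nondecreasing in $\tau$.
The flux of the gradient of $u$ through the sphere of radius $r$ tends to $0$ as $r\nearrow\pi$.
Hence $u$ is a weak supersolution with initial value $\delta_x$, and $k_\tau(x,x)\le\bar k(\tau,0)$.
Finally, $(4\pi\tau)^{n/2}\bar k(\tau,0)$ is $1+O(\tau)$ as $\tau\searrow0$ and grows polynomially as $\tau\to\infty$.
So it is at most $e^{c\tau}$ for some $c$ depending only on $n$.
\end{proof}

\begin{rem}
The bound in \cite[Cor.~4.7]{BP} is $Z_Q/Z_C\le c_3\,e^{c_2t\hbar^2}\,v_{0,n}(\rho)/v_{K,n}(\rho)$.
Here $\rho=\sqrt{t\hbar^2}$ is less than the injectivity radius $\iota$, and $v_{K,n}$ is the volume of balls in constant curvature $K$.
Since $v_{K,n}(\rho)\le e^{(n-1)K_-\rho^2/6}\,v_{0,n}(\rho)$, Proposition~\ref{prop:heat} shows that one can take $c_3=1$ if $c_2$ is allowed to depend on $n$, $K$, $\iota$, and $w_0$.
The dependence on $\iota$ is necessary.
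On a flat torus $\R^n/\Lambda$ with $L=\Delta$ and $V=0$ one has
\[
\frac{Z_Q}{Z_C}=\sum_{z\in\Lambda}e^{-|z|^2/4t\hbar^2}>1 .
\]
At $t\hbar^2=\iota^2/2$ this value does not change when the torus is shrunk, whereas $e^{c_2t\hbar^2}\to1$ for fixed $c_2$.
\end{rem}

\begin{rem}
The proof of Theorem~\ref{thm:main} would give arbitrary potentials and $\gamma\ge2$ in all dimensions $n\le5$ if \eqref{eq:line} were known for variable $U$ when $n=2,4,5$.
For $n\ge6$ the step from \eqref{eq:abel} to \eqref{eq:hinge} fails.
It remains open whether \eqref{eq:goal} holds on Cartan--Hadamard manifolds of every dimension, and whether it holds down to $\gamma=3/2$.
\end{rem}

\end{document}
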